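\documentclass[11pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Emb}{Emb}

\title[Embedded escaping geodesics]{Escaping Geodesics on Complete Surfaces:\\ Embedded lines via curve shortening flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A complete geodesic is said to escape if it tends to infinity in both directions. Answering a question of Cohn-Vossen, Bangert proved in 1981 that every complete Riemannian plane contains an escaping geodesic. He left open whether one can always be found without self-intersections. We show that it can: every complete non-compact Riemannian surface contains a properly embedded geodesic line. On the plane, a line can be made to cross any given closed geodesic. It is obtained as a diagonal limit of curve shortening flows, each selected from a one-parameter family by a continuity argument. We also show that every complete plane of finite area contains at least two injective geodesics, and this number is optimal.
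\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a complete, non-compact Riemannian surface. A unit speed solution $c:\bR\to M$ of
\begin{align*}
\nabla_{c'}c'=0
\end{align*}
is an \textit{escaping geodesic} if it is a proper map. If it is also injective, we call it a \textit{line}. Lines are not required to minimise length. When $M$ is diffeomorphic to $\bR^2$ we call it a \textit{complete plane}.

A family of closed curves $\{\alpha_t\}_{t\in[0,T)}$ in $M$ moves by curve shortening flow if
\begin{align}\label{csf}
\partial_t\alpha_t=\kappa\nu,
\end{align}
where $\kappa\nu$ is the curvature vector. This flow keeps curves embedded, and it is the standard tool for finding simple closed geodesics. We will use it to find lines.

\subsection{Background}
A surface with two ends contains a minimising line. On a plane minimisation fails, since every complete geodesic may have conjugate points. One can solve a min-max problem in a large disc and let the disc grow, but then three things can go wrong. The solutions may drift off to infinity, they may accumulate length in a compact set, and they may cross themselves.

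Cohn-Vossen \cite{CV} asked in 1936 whether every complete plane contains an escaping geodesic. Bangert \cite{BanConvex,BanEscaping} proved that it does, by separate arguments for planes with and without closed geodesics. He noted that he had found no general method giving escaping geodesics without self-intersections \cite[p.~59]{BanEscaping}; see also the discussion in \cite{CDL}. To our knowledge, the existence of a line on an arbitrary complete plane has remained open since.

Lines are known to exist under further hypotheses. Carlotto--De Lellis \cite{CDL} constructed uncountably many, of index at most one, on asymptotically conical planes of non-negative curvature. See also Bonk--Lang \cite[Proposition 6.1]{BL}, and Liu--Zhang--Zhou \cite{LZZ} for asymptotically conical manifolds of higher dimension. Chodosh--Ketover \cite{CK} treated the analogous problem for minimal planes in asymptotically flat $3$-manifolds without closed minimal surfaces. In general, lines can be scarce: Bangert--Suhr \cite{BS} found a complete plane with only two injective geodesics.

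\subsection{Results}
Our main theorem needs no assumption on curvature, area or behaviour at infinity.

\begin{theorem}\label{main}
Every complete, non-compact Riemannian surface contains a line.
\end{theorem}

The essential case is that of a plane containing a closed geodesic, and there we prove more. We call a non-empty compact set $Z$ a \textit{barrier} if each of its points is the midpoint of a non-constant geodesic segment contained in $Z$. Every closed geodesic, simple or not, is a barrier.

\begin{theorem}\label{anchored}
Let $Z$ be a barrier in a complete plane. Then there are a line $c$ and a constant $\Lambda$ such that $c(0)\in Z$ and
\begin{align}\label{escape}
d(c(0),c(u))\geq |u|-\Lambda\qquad\text{for all }u\in\bR.
\end{align}
\end{theorem}

Theorem \ref{anchored} also leads to a counterpart, for planes, of the Lusternik--Schnirelmann theorem on three simple closed geodesics. We identify geodesics with the same image. A unit vector is \textit{recurrent} if its orbit under the geodesic flow accumulates on it both as $t\to+\infty$ and as $t\to-\infty$.

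\begin{theorem}\label{two}
Let $P$ be a complete plane whose recurrent vectors are dense in the unit tangent bundle. Then $P$ contains at least two injective geodesics. More precisely, either $P$ contains two lines, or its only line has no conjugate points and a second injective geodesic accumulates on it.
\end{theorem}

\begin{remark}
By the Poincar\'e recurrence theorem, this applies to every complete plane of finite area. Two cannot be replaced by three in that class; see Section \ref{examples}. We make no claim about a second geodesic without the recurrence hypothesis.
\end{remark}

The proof of Theorem \ref{anchored} adapts an idea of Daniels-Holgate \cite{DH}, who constructs Brakke flows through a prescribed point of a fattening level-set flow. He evolves every leaf of a foliation by the $\varepsilon$-Allen--Cahn equation, uses continuity in the leaf to choose a solution whose nodal set contains the point, and takes a diagonal limit as $\varepsilon\to0$. We regularise by closing up the plane, far from $Z$, into a torus. We then evolve a family of non-contractible embedded curves that sweeps across $Z$. At each time some curve passes through a prescribed point of $Z$, and by the maximum principle a single curve meets $Z$ at all times. The diagonal limit, in the time and the size of the torus, is a geodesic which meets $Z$ and does not cross itself. It escapes because the whole family is longer than a shortest non-contractible loop based near $Z$ by at most a constant independent of the torus.

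Several other ingredients are classical. The division into two cases, and the use of a closed geodesic to localise a min-max argument, are due to Bangert \cite{BanEscaping}. Barriers are a special case of White's $(1,0)$-sets \cite{White}. Our treatment of planes without barriers combines convexity arguments in the style of \cite{BanConvex} (see also \cite[\S6]{AM}) with a flip argument as in \cite{BL,CK}. We claim no novelty for the existence of a line in that case, or on surfaces other than the plane, but we include proofs of both.

\section{Background and Preliminary results}
Surfaces are smooth, connected and without boundary. Throughout, $P$ is an oriented complete plane, $L$ denotes length, and $c_v$ is the geodesic with unit initial velocity $v$. Convergence of curves means $C^1$ convergence on compact intervals, unless stated otherwise.

\subsection{Geodesics}
\begin{definition}
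A \textit{crossing} of a curve $c$ is a pair $s<t$ with $c(s)=c(t)$. If $(a,b)$ is the only crossing of $c|_{[a,b]}$, we call $c|_{[a,b]}$ a \textit{simple loop} of $c$. The \textit{sign} of an oriented Jordan curve in $P$ is its winding number, $\pm1$, about the points it encloses.
\end{definition}

If Jordan curves converge uniformly to a Jordan curve, their signs eventually agree with that of the limit.

\begin{lemma}\label{crossings}
Let $c$ be a non-periodic geodesic. Its crossings are transverse, and finite in number on each compact interval. If $c_i\to c$, then every bounded sequence of crossings of the $c_i$ subconverges to a crossing of $c$. Moreover, every sufficiently small neighbourhood in $\bR^2$ of a crossing of $c$ contains exactly one crossing of $c_i$ for large $i$.
\end{lemma}
\begin{proof}
Let $(s,t)$ be a crossing. If $c'(s)=c'(t)$, then $c$ is periodic. If $c'(s)=-c'(t)$, then $c(s+u)=c(t-u)$ for all $u$, so $c'$ vanishes at $(s+t)/2$. Hence the crossing is transverse. The rest follows from the inverse function theorem and the fact that the $c_i$ are uniformly locally injective.
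\end{proof}

\begin{lemma}\label{limits}
Let $c_j:[-T_j,T_j]\to M$ be injective unit speed curves with $T_j\to\infty$, with $c_j(0)$ bounded, and with $\int_{c_j}\kappa^2\to0$. Then a subsequence converges to a geodesic $c$ which is periodic or injective. If the $c_j$ satisfy \eqref{escape} on their domains with a common constant $\Lambda$, then $c$ is a line satisfying \eqref{escape}.
\end{lemma}
\begin{proof}
We may assume $c_j'(0)\to v$. On each compact interval $\int|\kappa|\to0$, so Gr\"onwall's inequality gives $c_j\to c_v$. If $c_v$ is not periodic, it is injective by Lemma \ref{crossings}. Inequality \eqref{escape} passes to the limit and makes $c_v$ proper.
\end{proof}

\begin{lemma}\label{shortest}
Let $M$ be complete, let $\Gamma$ be a proper subgroup of $\pi_1(M,q)$, and let $\alpha:[0,m]\to M$ be a shortest loop at $q$ whose class is not in $\Gamma$. Then $\alpha$ is a geodesic, is injective on $[0,m)$, and satisfies $d(q,\alpha(s))=\min(s,m-s)$.
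\end{lemma}
\begin{proof}
The loop minimises in its homotopy class, so it is a geodesic. A path from $q$ to $\alpha(s)$ shorter than $\min(s,m-s)$ would split $\alpha$ into two shorter loops, and one of these would lie outside $\Gamma$. This proves the distance formula. A crossing other than $(0,m)$ must therefore have the form $(s,m-s)$ with $0<s<m/2$. Both halves of $\alpha$ minimise beyond the crossing point, so $\alpha'(s)=-\alpha'(m-s)$. This is impossible, as in Lemma \ref{crossings}.
\end{proof}

\begin{lemma}\label{jacobi}
Suppose geodesics $c_i$ and $\tilde c_i$ both converge to $c:\bR\to M$, and that for each $T$ the arcs $c_i([-T,T])$ and $\tilde c_i([-T,T])$ are disjoint for large $i$. Then $c$ has no conjugate points.
\end{lemma}
\begin{proof}
Over any compact interval, write $c_i$ and $\tilde c_i$ as normal graphs over $c$. The difference of the graph functions has no zero. After dividing by the norm of its $1$-jet at $0$, it subconverges to a non-trivial normal Jacobi field which does not change sign, and so has no zero. The claim follows from the Sturm separation theorem.
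\end{proof}

\subsection{Curve shortening flow}
We use Grayson's theorem in the following form. The space $\Emb(S^1,T)$ of smooth embeddings carries the $C^\infty$ topology.

\begin{theorem}[{\cite{Grayson}; see \cite[Theorem 2.1]{DMMS}}]\label{grayson}
Let $T$ be a closed oriented Riemannian surface. Each $\alpha_0\in\Emb(S^1,T)$ has a unique maximal evolution $\alpha_t\in\Emb(S^1,T)$ by \eqref{csf}. It depends continuously on $(t,\alpha_0)$ and satisfies
\begin{align}\label{dissipation}
\frac{d}{dt}L(\alpha_t)=-\int_{\alpha_t}\kappa^2 .
\end{align}
If $L(\alpha_t)$ is bounded away from $0$, the flow exists for all $t\geq 0$.
\end{theorem}

In particular, the flow of a non-contractible embedded curve exists for all time.

\section{Barriers and Length Estimates}
We first show that the flow cannot run into a barrier, and we construct initial curves of controlled length. We then describe the geodesics in a region that contains no barrier.

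\subsection{Barriers}
\begin{definition}
A \textit{polygon} is a closed disc in $P$ bounded by a simple closed broken geodesic. Its \textit{corners} are the boundary points with interior angle different from $\pi$. It is \textit{convex} if all interior angles are at most $\pi$, and \textit{concave} if all are at least $\pi$.
\end{definition}

\begin{remark}\label{barrierexamples}
A concave polygon is a barrier, since a side can be prolonged past a corner inside the polygon. If a half-geodesic $c|_{[0,\infty)}$ is bounded, then its set of limit points is a compact union of complete geodesics, and so is also a barrier.
\end{remark}

\begin{lemma}[Avoidance Lemma]\label{avoid}
Let $Z$ be a barrier and let $\alpha_t$ be a curve shortening flow of embedded closed curves. If $\alpha_{t_1}$ is disjoint from $Z$, then so is $\alpha_t$ for all $t\geq t_1$.
\end{lemma}
\begin{proof}
Otherwise there is a first time $t_0>t_1$ at which the curve meets $Z$, say at $z$. Let $\gamma\subset Z$ be a geodesic segment with midpoint $z$. Transverse intersections are stable, so $\alpha_{t_0}$ is tangent to $\gamma$ at $z$. Near $z$, and for $t\leq t_0$ close to $t_0$, the curve $\alpha_t$ is therefore the normal graph of a function $w(\cdot,t)$ over $\gamma$. For $t<t_0$ this function has no zero. Since $\gamma$ is a static solution of \eqref{csf}, $w$ solves a homogeneous linear parabolic equation with bounded coefficients. As $w(z,t_0)=0$, this contradicts the strong maximum principle.
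\end{proof}

\subsection{Length Estimates}\label{tori}
Fix a compact set $Z\subset P$, a point $p\in P$, and $r>0$ with $3r$ less than the injectivity radius at $p$. Since $P$ is diffeomorphic to $\bR^2$, there is a compactly supported diffeomorphism $\varphi$ of $P$ with $Z\subset\varphi(B(p,r/2))$. Choose $R>2r$ such that $\varphi$ is the identity outside $B(p,R)$. Then $Z\subset B(p,R)$.

For each $j\geq1$, choose a smooth closed disc $\Delta_j\subset P$ containing $B(p,R+j+1)$. Attach a torus with one hole to $\Delta_j$, and extend the metric of $\Delta_j$ in any smooth way. This gives a Riemannian torus $T_j$, to which $\varphi$ extends by the identity. Let $m_j$ be the length of a shortest non-contractible loop in $T_j$ based at $p$.

\begin{proposition}\label{family}
There is a constant $\Lambda_0$ such that, for every $j$, there is a continuous family $\{\alpha_s\}_{s\in[0,1]}$ of non-contractible curves in $\Emb(S^1,T_j)$ with the following properties:
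\begin{enumerate}
\item $L(\alpha_s)\leq m_j+\Lambda_0$ for all $s$;
\item $\alpha_0$ and $\alpha_1$ are disjoint from $Z$;
\item the map $(s,\theta)\mapsto\alpha_s(\theta)$ has degree $\pm1$ over each point of $Z$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\beta$ be a loop realising $m_j$. By Lemma \ref{shortest} it is simple, it has length $2R$ in $B(p,R)$, and it meets $B(p,2r)$ in two distinct radii.

We work in normal coordinates at $p$. Let $a$ and $b$ be the points where these radii meet $\partial B(p,r)$. The Euclidean circular arcs from $a$ to $b$ in $\overline{B(p,r)}$, together with the straight segment, form a one-parameter family. It starts and ends with the two arcs of $\partial B(p,r)$, and it foliates the disc. Each arc has Euclidean length at most $2\pi r$, and turns through at most $\pi/2$ where it joins the radii. Replace $\beta\cap B(p,r)$ by these arcs, and round off the two junctions, continuously in the parameter, within distance $r/4$ of $a$ and $b$.

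We obtain smooth embedded curves $\beta_s$, $s\in[0,1]$, which agree with $\beta$ outside $B(p,2r)$. Their length in $B(p,2r)$ is at most a constant $C_0$ depending only on the metric in that ball. The curves $\beta_0$ and $\beta_1$ miss $B(p,r/2)$, and their difference is a cycle winding once around it. Hence the family has degree $\pm1$ over $B(p,r/2)$.

Set $\alpha_s=\varphi\circ\beta_s$. These curves are homotopic to $\beta$, and (2) and (3) hold by the choice of $\varphi$. Finally,
\begin{align*}
L(\alpha_s)\leq m_j+(2R+C_0)\sup|d\varphi|,
\end{align*}
and the last term does not depend on $j$.
\end{proof}

This bound forces a curve through $Z$ to move away from $Z$ almost as fast as possible.

\begin{lemma}[Escape Lemma]\label{escapelemma}
Let $c$ be a non-contractible embedded closed curve in $T_j$, parametrised by arclength, with $c(0)\in Z$ and $L(c)\leq m_j+\Lambda_0$. Then $c|_{[-j,j]}$ is an injective curve in $\Delta_j\subset P$, and
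\begin{align*}
d(c(0),c(u))\geq|u|-\Lambda_0-2R\qquad\text{for }|u|\leq j,
\end{align*}
where $d$ is the distance in $P$.
\end{lemma}
\begin{proof}
Any path of length at most $j$ starting in $Z$ stays in $\Delta_j$. Since $c$ is non-contractible, it leaves $\Delta_j$. So $L(c)>2j$, which gives the first claim. Now replace the arc of $c$ between the parameters $0$ and $u$ by a minimising geodesic of $P$. Both arcs lie in the disc $\Delta_j$, so the new curve is still non-contractible. Joining it to $p$ by a path of length at most $R$, traversed in both directions, we find
\begin{align*}
m_j\leq L(c)-|u|+d(c(0),c(u))+2R.
\end{align*}
The estimate follows.
\end{proof}

\subsection{Regions without barriers}
In this subsection, $X$ is either $P$ or the closure of one of the two components of $P\setminus\sigma$, for a line $\sigma$. In the second case $X$ is homeomorphic to a closed half-plane, and a geodesic in $X$ that touches $\sigma$ at an interior parameter is part of $\sigma$. \textit{We assume throughout the subsection that $X$ contains no barrier.} In particular, $X$ contains no closed geodesic.

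\begin{lemma}[Hull Lemma]\label{hull}
Every polygon $Q\subset\inte X$ is contained in a convex polygon $C\subset\inte X$ with the following properties.
\begin{enumerate}
\item $C$ has at least one corner, and each corner of $C$ is a corner of $Q$.
\item $L(\partial C\cap\inte D)\leq L(\partial D)$ for every polygon $D\subset X$ whose interior meets that of $Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $N$ be the set of points of $X$ at distance at most $L(\partial Q)$ from $Q$. Take polygons $D_1\subset D_2\subset\cdots$ whose interiors relative to $X$ contain $N$ and exhaust $X$. Let $\beta_k$ be a shortest non-contractible closed curve in the annulus $D_k\setminus\inte Q$. It is simple, since a crossing would split it into two shorter curves, one of them non-contractible. Away from the corners of $Q$ and $D_k$ the annulus is locally convex, so $\beta_k$ is a geodesic there. Thus $\beta_k$ bounds a polygon $C_k\supset Q$. By minimality, the interior angle of $C_k$ is at most $\pi$ at a corner of $Q$, and at least $\pi$ at a corner of $D_k$.

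If $\beta_k$ missed $Q$, then $C_k$ would be concave, and hence a barrier. So $\beta_k$ meets $Q$, and since $L(\beta_k)\leq L(\partial Q)$ it lies in $N$. Therefore $C_k$ is convex and its corners are corners of $Q$. It has a corner because $\beta_k$ is not a closed geodesic. When $X$ is a half-plane, $\beta_k\cap\sigma$ is compact and open in $\sigma$, and hence empty.

Put $C=C_1$. Every $\beta_k$ lies in $N\subset D_1$, so $\partial C$ is a shortest non-contractible closed curve in all of $X\setminus\inte Q$. For $D$ as in (2), the outer boundary of $C\cup D$ is a competitor. Hence $L(\partial C)\leq L(\partial C\setminus\inte D)+L(\partial D)$, which is (2).
\end{proof}

\begin{proposition}\label{limitline}
Let $c:[0,\infty)\to\inte X$ be an injective geodesic. Suppose $c'(t_i)\to v$ for some $t_i\to\infty$, where $v$ is based at a point $x\in\inte X$. Then $c_v$ is a line in $\inte X$.
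\end{proposition}
\begin{proof}
The geodesic $c_v$ lies in $X$ and passes through $x$, so it lies in $\inte X$. It is not periodic, so it is injective by Lemma \ref{limits}. We must show that it is proper. We may assume $t_{i+1}-t_i\to\infty$.

Choose geodesic triangles $B_i$ with diameters tending to $0$, containing $x$, $c(t_i)$ and $c(t_{i+1})$ in their interiors, and with no vertex on $c([t_i,t_{i+1}])$. The part of this arc outside $B_i$ consists of finitely many disjoint arcs with distinct endpoints on $\partial B_i$. Add them to $B_i$ one at a time, filling in the enclosed region at each step. The result is a polygon $Q_i\subset\inte X$ whose corners all lie on $\partial B_i$. Let $C_i\supset Q_i$ be given by Lemma \ref{hull}.

Fix $\rho>0$ such that $B=\overline{B(x,2\rho)}$ is strongly convex. Put $y_i^+=c(t_i+\rho)$ and $y_i^-=c(t_{i+1}-\rho)$, so that $y_i^\pm\to c_v(\pm\rho)$. Any corner $z$ of $C_i$ lies in $B_i$, so it can be joined to $y_i^\pm$ within $C_i\cap B$. This set is locally convex, so a shortest such path is a geodesic, and must be the unique geodesic in $B$ from $z$ to $y_i^\pm$. Hence the tangent sector of $C_i$ at $z$ contains unit vectors within $o(1)$ of both $v$ and $-v$, uniformly in $z$. The sector has angle less than $\pi$, so its two edges are within $o(1)$ of $v$ and $-v$. In other words, at each corner the incoming and outgoing tangents of $\partial C_i$ are both close to $v$, or both close to $-v$.

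Call a side of $C_i$ \textit{long} if its length exceeds $\rho$. Any other side stays in $B$ and joins two points of $B_i$, so it has length $o(1)$. There is a long side, because $C_i$ contains $y_i^\pm$. Let $e_i$ be a long side and let $\tilde e_i$ be the next long side along $\partial C_i$; they may coincide. The tangent cannot switch between $v$ and $-v$ at a corner or along a short side. So, after passing to a subsequence, the final tangent of $e_i$ and the initial tangent of $\tilde e_i$ converge to the same vector $w\in\{v,-v\}$.

The lengths of $e_i$ and $\tilde e_i$ tend to infinity, since otherwise $c_v$ would return to $x$. Thus the two halves of $c_w$ are limits of these sides. By Lemma \ref{hull}(2), each half spends time at most $L(\partial D)$ in $\inte D$, for every polygon $D\subset X$ with $x\in\inte D$. So $c_w$ spends finite time in each bounded set. As it has unit speed, it is proper.
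\end{proof}

Consider a geodesic arc with finitely many crossings, and at least one. Its \textit{first loop} is the simple loop given by the crossing $(a,b)$ with $b$ smallest. Its \textit{last loop} is the one given by the crossing with $a$ largest. Both are oriented by the arc. A \textit{chord} of a polygon $C$ is a maximal geodesic arc in $\inte C$.

\begin{lemma}[Loop Lemma]\label{loops}
Let $C\subset X$ be a convex polygon, and let $\cN$ be the set of unit vectors over $\inte C$ whose chord is not injective. Then all chords have finite length, $\cN$ is open, and the sign of the first loop is locally constant on $\cN$. Moreover, the first and last loops of a chord have the same sign.
\end{lemma}
\begin{proof}
By Remark \ref{barrierexamples}, the chord through $v$ is defined on a bounded interval $(\tau_-(v),\tau_+(v))$. Near an endpoint of the chord, $C$ lies on one side of a geodesic through that point which misses $\inte C$. The chord cannot be tangent to this geodesic, so its extension leaves $C$ immediately. Hence $\tau_\pm$ are continuous, and $c_v$ does not close up smoothly on $[\tau_-,\tau_+]$. The conclusions of Lemma \ref{crossings} therefore hold on this closed interval. The only possible crossing that involves an endpoint is $(\tau_-,\tau_+)$. It follows that $\cN$ is open, and that the first and last loops vary continuously on $\cN$. So their signs are locally constant.

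Let $\cM\subset\cN$ be the set where the two signs differ. It is open, and relatively closed in $\cN$. Suppose $v_i\in\cM$ converge to a vector $v\notin\cN$ over $\inte C$. All crossings of the chords through $v_i$ then converge to $(\tau_-(v),\tau_+(v))$. By Lemma \ref{crossings}, these chords have only one crossing for large $i$. Their first and last loops coincide, which is a contradiction.

So $\cM$ is open and closed in the unit tangent bundle of $\inte C$, which is connected. The polygon $C$ has a corner, and a short minimising segment cutting off that corner is an injective chord. Hence $\cM$ is empty.
\end{proof}

\section{The Family of curve shortening flows}
Let $Z\subset P$ be a barrier, and let $T_j$ and $\{\alpha_s\}$ be as in Section \ref{tori}. By Theorem \ref{grayson}, each $\alpha_s$ has an evolution $\alpha_{s,t}$ in $T_j$ for all $t\geq0$, and this is continuous in $(s,t)$.

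\begin{proposition}\label{pinned}
For each $j$ there is an $s_j\in[0,1]$ such that $\alpha_{s_j,t}$ meets $Z$ for every $t\geq0$.
\end{proposition}
\begin{proof}
Fix $z\in Z$. By Lemma \ref{avoid}, the curves $\alpha_{0,t}$ and $\alpha_{1,t}$ never contain $z$. So the degree over $z$ of the map $(s,\theta)\mapsto\alpha_{s,t}(\theta)$ does not depend on $t$, and it equals $\pm1$. Thus at each time some curve of the family passes through $z$, and the compact set
\begin{align*}
I_t=\{s\in[0,1]:\alpha_{s,t}\cap Z\neq\emptyset\}
\end{align*}
is non-empty. By Lemma \ref{avoid} again, $I_{t'}\subset I_t$ for $t'\geq t$. Take any $s_j\in\bigcap_{t\geq0}I_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{anchored}]
By \eqref{dissipation}, for each $j$ there is a time $t_j$ at which the curve $c_j=\alpha_{s_j,t_j}$ satisfies
\begin{align*}
\int_{c_j}\kappa^2\leq\frac1j\qquad\text{and}\qquad L(c_j)\leq m_j+\Lambda_0.
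\end{align*}
This curve is embedded and non-contractible, and it meets $Z$. Parametrise it by arclength with $c_j(0)\in Z$. By Lemma \ref{escapelemma}, the arcs $c_j|_{[-j,j]}$ are injective curves in $P$ satisfying \eqref{escape} with $\Lambda=\Lambda_0+2R$. By Lemma \ref{limits}, a subsequence converges to the required line.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $M$ is a plane containing a barrier, apply Theorem \ref{anchored}.

Suppose $M$ is a plane without barriers. Fix $x\in M$, and use Lemma \ref{hull} to find convex polygons $C_j\supset B(x,j+1)$. We claim that some chord of $C_j$ through $x$ is injective. If not, the sign of the first loop is a locally constant function on the circle of unit vectors at $x$, and hence is constant. But the first loop for $-v$ is the reverse of the last loop for $v$. By Lemma \ref{loops}, the function therefore takes opposite values at $v$ and $-v$. This proves the claim. Since $M$ has no closed geodesic, Lemma \ref{limits} gives an injective geodesic through $x$. Either it is proper, or Proposition \ref{limitline} applies to one of its halves. In both cases $M$ contains a line.

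Finally, suppose $M$ is not a plane. If it has at least two ends, a minimising geodesic joining two of them is a line. Otherwise, by the classification of surfaces \cite{Richards}, $M$ contains a handle or a cross-cap. So there are closed curves $\gamma$ and $\delta$ through a point $p$ with odd intersection number. Let $q_j\to\infty$, and let $c_j$ be a shortest loop at $q_j$ having odd intersection number with $\gamma$. By Lemma \ref{shortest}, it is a geodesic and is injective apart from its endpoints. Parametrise it on $[-a_j,b_j]$ with $c_j(0)\in\gamma$, and put $d_j=d(q_j,c_j(0))$. Comparison with the loop which runs from $q_j$ to $p$, around $\delta$ and back gives
\begin{align*}
a_j+b_j\leq 2d_j+\Lambda,\qquad\text{where }\Lambda=2L(\gamma)+L(\delta).
\end{align*}
Since $a_j,b_j\geq d_j$, both are at most $d_j+\Lambda$. For $0\leq u\leq b_j$ we obtain
\begin{align*}
d(c_j(0),c_j(u))\geq d_j-(b_j-u)\geq u-\Lambda,
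\end{align*}
and similarly for $u\leq0$. Lemma \ref{limits} now gives a line.
\end{proof}

\section{The Second Geodesic}
In this section we prove Theorem \ref{two}. Let $P$ have dense recurrent vectors. By Theorem \ref{main} it contains a line $\sigma$, and we may assume that $\sigma$ is the only one. Let $H$ and $H'$ be the closed half-planes bounded by $\sigma$.

Neither half-plane contains a barrier. Indeed, if $Z\subset H$ were a barrier, then $Z\cap\sigma$ would be compact and open in $\sigma$, and hence empty. Theorem \ref{anchored} would then give a second line.

Suppose some complete injective geodesic is disjoint from $\sigma$. It is not proper, and by Proposition \ref{limitline} all its limit vectors are based on $\sigma$. They are tangent to $\sigma$, since the geodesic does not cross $\sigma$. By Lemma \ref{jacobi}, $\sigma$ has no conjugate points, and the second alternative of Theorem \ref{two} holds. It therefore suffices to reach a contradiction from the following assumption, which we make for the rest of the section:
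\begin{align}\label{hyp}
\text{every complete injective geodesic meets }\sigma.
\end{align}
We will construct a line that crosses $\sigma$ exactly once.

\begin{lemma}\label{returns}
If $v$ is recurrent, then $c_v$ crosses $\sigma$ at arbitrarily large positive and negative times.
\end{lemma}
\begin{proof}
Since $c_v\neq\sigma$, any intersection is transverse, and by recurrence it is enough to find one. Suppose instead that $c_v$ lies in $\inte H$, say. It is not periodic, and by \eqref{hyp} it is not injective. So it has a simple loop.

By recurrence and Lemma \ref{crossings}, $c_v$ has a second simple loop, on a much later interval, which is close to the first. The open discs bounded by the two loops intersect. They are distinct, since the loops have only finitely many common points. Hence one loop meets the open disc $O$ bounded by the other. By recurrence, there are $a<b$ with $c_v(a),c_v(b)\in O$ and $\partial O\subset c_v((a,b))$. Then $O\cup c_v([a,b])$ is a barrier in $H$, which is a contradiction.
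\end{proof}

Let $\bA\cong\bR\times(0,\pi)$ be the set of unit vectors based on $\sigma$ and pointing into $\inte H$.

\begin{definition}
For $v\in\bA\cup(-\bA)$, let $b$ be the first positive time at which $c_v(b)$ lies on $\sigma$ or on $c_v((0,b))$. In the first case, close up $c_v|_{[0,b]}$ by the segment of $\sigma$ from $c_v(b)$ to $c_v(0)$. In the second case, take the simple loop ending at time $b$. The \textit{label} $\ell(v)\in\{\pm1\}$ is the sign of the resulting Jordan curve. If there is no such time $b$, then $\ell(v)$ is undefined.
\end{definition}

\begin{proposition}\label{labels}
The label has the following properties on $\bA$, and likewise on $-\bA$.
\begin{enumerate}
\item If $c_v$ first returns to $\sigma$ at time $\tau$, then $\ell(-c_v'(\tau))=-\ell(v)$.
\item The sets $F_\pm=\{v\in\bA:\ell(v)=\pm1\}$ are open, non-empty and connected.
\end{enumerate}
\end{proposition}
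\begin{proof}
(1) If $c_v|_{(0,\tau)}$ is injective, the two labels come from the same Jordan curve with opposite orientations. Otherwise, choose $\delta>0$ so that all its crossings lie in $[\delta,\tau-\delta]$. By Lemma \ref{hull}, $c_v([\delta,\tau-\delta])$ lies in the interior of a convex polygon $C\subset\inte H$. The chord of $C$ containing it is part of $c_v|_{(0,\tau)}$ and has the same crossings. The two labels are the signs of the first loop and of the reversed last loop, so Lemma \ref{loops} gives the claim.

(2) Suppose $\ell(v)$ is defined and $v_i\to v$. The intersection at time $b$ is transverse, so the corresponding times $b_i$ exist for large $i$, and $b_i\to b$. If $c_v(b)\neq c_v(0)$, the same case of the definition applies to $v_i$ and $v$. If $c_v(b)=c_v(0)$, then either $c_{v_i}(b_i)\in\sigma$, or the loop for $v_i$ starts at a time tending to $0$. In every case the Jordan curves converge uniformly, so $\ell(v_i)=\ell(v)$ for large $i$. Thus $F_\pm$ are open. They are non-empty by (1) and Lemma \ref{returns}.

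To prove connectedness, let $E$ be the unit tangent bundle of $\inte H$, so that $H_1(E)\cong\bZ$. Let $U\subset E$ be the set of vectors whose geodesic meets $\sigma$ in the past. This is the open set swept out by flowing $\bA$ until its first return to $\sigma$, so it is connected. Following geodesics backwards defines a continuous map $\Pi:U\to\bA$.

Let $V\subset E$ be the set of vectors whose maximal geodesic in $\inte H$ either reaches $\sigma$ in the future or has a crossing. This set is open. It contains $-U$, which is connected and, by Lemma \ref{returns}, dense in $E$. So $V$ is connected. By \eqref{hyp}, $U\cup V=E$. The Mayer--Vietoris sequence
\begin{align*}
H_1(E)\longrightarrow\tilde H_0(U\cap V)\longrightarrow\tilde H_0(U)\oplus\tilde H_0(V)=0
\end{align*}
shows that $U\cap V$ has at most two components. The same is then true of $\Pi(U\cap V)=F_+\cup F_-$. Since $F_+$ and $F_-$ are disjoint, open and non-empty, each is connected.
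\end{proof}

\begin{proposition}\label{unlabelled}
There is a $v\in\bA$ for which neither $\ell(v)$ nor $\ell(-v)$ is defined.
\end{proposition}
\begin{proof}
Suppose not, and put $G_\pm=\{v\in\bA:\ell(-v)=\pm1\}$. Then $\bA$ is covered by the open sets $F=F_+\cup F_-$ and $G=G_+\cup G_-$, each of which has two components. As $\bA$ is contractible, the Mayer--Vietoris sequence shows that $F\cap G$ has exactly three components. As $\bA$ is connected, at least three of the four sets $F_\pm\cap G_\pm$ are non-empty. Hence the locally constant map
\begin{align*}
\lambda:F\cap G\to\{\pm1\}^2,\qquad\lambda(v)=(\ell(v),\ell(-v)),
\end{align*}
omits exactly one value, which we write as $-e$. It follows that $\lambda\cdot e\geq0$ on $F\cap G$, and that $\lambda\cdot e=2$ on a non-empty open set $W\subset\bA$.

The strip $\bA$ is transverse to the geodesic flow, so $W$ contains a recurrent vector $v$. Let $0=t_0<t_1<\cdots$ be the non-negative times at which $c_v$ meets $\sigma$, and let $u_k=(-1)^kc_v'(t_k)\in\bA$. By Lemma \ref{returns}, each $u_k$ lies in $F\cap G$. Proposition \ref{labels}(1), applied in $H$ and in $H'$, gives
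\begin{align*}
\ell(u_k)+\ell(u_{k+1})=0\quad\text{for $k$ even},\qquad\ell(-u_k)+\ell(-u_{k+1})=0\quad\text{for $k$ odd}.
\end{align*}
So the partial sums of $\sum_k\lambda(u_k)\cdot e$ are bounded. On the other hand, every term is non-negative, and infinitely many equal $2$ by recurrence. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Let $v$ be as in Proposition \ref{unlabelled}. The two halves of $c_v$ are injective and lie on opposite sides of $\sigma$, so $c_v$ is injective. Suppose $c_v'(t_i)\to w$ for some $|t_i|\to\infty$. Since $\sigma$ is the only line, Proposition \ref{limitline} shows that $w$ is based on $\sigma$. It is tangent to $\sigma$, because $c_v$ crosses $\sigma$ only once. The arcs $c_v(t_i+\cdot)$ then converge to $\sigma$, so for large $i$ they meet the transverse segment $c_v([-1,1])$. This contradicts injectivity.

Hence $c_v$ is proper, and is a line different from $\sigma$. This is the required contradiction to \eqref{hyp}.
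\end{proof}

\section{Examples}\label{examples}
We finish by showing that the conclusions above cannot be much improved.

\subsection{A cusp with two injective geodesics}
The idea of perturbing a surface of revolution so that only two injective geodesics survive is due to Bangert--Suhr \cite{BS}. We give a version with finite area, to which Theorem \ref{two} applies.

Let $g_0=dr^2+f(r)^2d\theta^2$, where $f(r)=r$ near $0$, $f(r)=e^{-r}$ for $r\geq1$, and the only critical point of $f$ is a non-degenerate maximum. Take a non-zero function $\chi\geq0$ in $C_c^\infty((0,1))$, and set
\begin{align*}
g_\varepsilon=e^{2\varepsilon\psi}g_0,\qquad\psi=\chi(r)\cos2\theta .
\end{align*}
These metrics are complete and have finite area. With $y=e^r$, the end $\{r\geq1\}$ is the hyperbolic cusp $(d\theta^2+dy^2)/y^2$. There, a geodesic with angular momentum $J=0$ is a meridian, and one with $J\neq0$ is an arc of a semicircle of radius $1/|J|$. In particular, every complete geodesic meets $\{r\leq1\}$. We claim that for small $\varepsilon>0$ there are exactly two injective geodesics.

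First, every complete geodesic of $g_0$ has conjugate points. Along the equator the curvature is positive. Any other geodesic with $J\neq0$ oscillates between two parallels, and the normal part of $\partial_\theta$ is a non-trivial Jacobi field vanishing at each turning point. Along a meridian, the odd extension of $f$ is a Jacobi field. If $h$ is an independent one, then $(h/f)'$ is a non-zero multiple of $f^{-2}$, which is integrable neither at $0$ nor at $\pm\infty$. So $h$ vanishes on each side of the pole. Having conjugate points is an open condition, so by compactness of $\{r\leq1\}$ the same holds for $g_\varepsilon$ when $\varepsilon$ is small. Now let $c$ be an injective geodesic of $g_\varepsilon$. If $c'(t_i)$ converged, with $|t_{i+1}-t_i|\to\infty$, then Lemma \ref{jacobi} applied to $c(t_i+\cdot)$ and $c(t_{i+1}+\cdot)$ would give a geodesic without conjugate points. So $c$ is proper.

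Consequently, $c$ comes in from infinity along a meridian $\{\theta=\theta_0,\ r\geq1\}$. For small $\varepsilon$ it crosses $\{r\leq1\}$ close to a $g_0$-meridian, and re-enters the cusp with some angular momentum $J_\varepsilon(\theta_0)$. Hamilton's equations give $J'=\varepsilon\,\partial_\theta\psi$ along unit speed geodesics. Thus $J_\varepsilon/\varepsilon$ converges smoothly, as $\varepsilon\to0$, to
\begin{align*}
-4\sin2\theta_0\int_0^1\chi\,dr .
\end{align*}
So $J_\varepsilon$ is uniformly small and has exactly four zeros. If $J_\varepsilon(\theta_0)\neq0$, then $\theta$ changes by more than $2\pi$ during the next passage through the cusp, and $c$ meets its own incoming meridian. Hence there are at most four oriented injective geodesics, and at most two unoriented ones. By Theorem \ref{two} there are exactly two.

\subsection{What cannot be prescribed}
In this example both lines have conjugate points. So Theorem \ref{main} becomes false if the line is required to be minimising, or even stable.

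The disc $Z=\{r\leq1\}$ is a barrier, since geodesics tangent to its boundary bend into it. The proof of Proposition \ref{pinned} gives, for each point of $Z$ and each time, a flow passing through that point at that time, just as in \cite{DH}. Yet only the points of two curves lie on a line. Thus in Theorem \ref{anchored} one can prescribe a barrier which the line must meet, but not the point at which it does so.

\end{document}
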